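\documentclass[12pt]{amsart}

\usepackage{amsmath,amsfonts,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{defn}[thm]{Definition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\IP}{\mathbb{P}}
\newcommand{\IE}{\mathbb{E}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\GG}{\mathbb{G}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\br}[1]{\langle #1\rangle}

\begin{document}

\title[Equations driven by fractional Brownian motion]{Differential equations driven by fractional Brownian motion: the exact smoothness needed for uniqueness}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{Primary 60H10; Secondary 60G22, 60L20}

\begin{abstract}
For a system $dy=f(y)dB$ driven by fractional Brownian motion of index $H$, rough path theory gives uniqueness when $f$ has more than $1/H$ derivatives. We show that for nondegenerate $f$ and $H>\frac12$ the true threshold is exactly half of this. If $f\in C^{1/(2H)}$ then almost every driving path gives a unique solution through every point. On the other hand an explicit $f$ in the plane, which misses this class by an arbitrarily small power of a logarithm, admits no strong solution from any starting point. This proves a conjecture of Matsuda and Mayorcas and settles the borderline case which they left open. We also show that uniqueness can fail at every exponent below $1/(2H)$ when $\frac14<H<\frac12$.
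\end{abstract}

\maketitle

\section{Introduction}\label{int}

The theory of Lyons \cite{l94,l98} gives a meaning to the system
\begin{equation}\label{eq1}
dy^i=\sum_{j=1}^df^i_j(y)dx^j,\qquad y^i(0)=y^i_0,\qquad i=1,\cdots,n
\end{equation}
when the path $x$ has only finite $p$-variation, and shows that the solution is unique if $f\in C^\gamma$ with $\gamma>p$. For $p<3$, Davie \cite{d} proved that $\gamma=p$ is enough and that no smaller exponent will do. He also showed that the answer changes if $f$ is fixed first and $x$ is then chosen at random. Almost every Brownian path in $\R^6$ admits an $f\in C^{2-\epsilon}$ for which uniqueness fails. Yet if $f\in C^{1+\epsilon}$ is fixed and is {\em nondegenerate}, meaning that it has rank $n$ at every point, then almost every Brownian path gives uniqueness. The proof of the second fact depends on It\^o calculus. One of the main uses of rough paths is to treat noises which have no such calculus, and it is natural to ask how smooth a fixed nondegenerate $f$ must then be.

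The standard example of such a noise is fractional Brownian motion $B$ of index $H$, for which the deterministic theory requires $\gamma>1/H$. We take $x=B$ from now on, and write
\[\gamma_H=\frac1{2H}.\]
Matsuda and Mayorcas \cite{mm}, improving on \cite{mp}, proved that for nondegenerate $f$ there is at most one {\em adapted} solution if $H>\frac12$ and $\gamma>\gamma_H$, or if $\frac13<H\leq\frac12$ and $\gamma>\frac1H-1$. For $H>\frac12$ they conjectured that this can fail when $\gamma<\gamma_H$, and expected it to hold when $\gamma=\gamma_H$ \cite[Remark 1.5]{mm}. They also asked about uniqueness for individual driving paths, and about the existence of a flow.

In this paper we answer these questions for $H>\frac12$. If $f\in C^{\gamma_H}$ is nondegenerate then, with probability 1, exactly one solution passes through each point, whether adapted or not, and the solutions form a flow of homeomorphisms (Theorem \ref{tha}). In the other direction, for each $\nu>0$ we give a lacunary trigonometric series $f$ on $\R^2$, uniformly close to the identity matrix and with modulus of continuity $r^{\gamma_H}(\log\frac1r)^\nu$, for which uniqueness and strong existence fail from every starting point (Theorem \ref{thb}). So in every dimension $n\geq2$ the condition $\gamma\geq\gamma_H$ is necessary and sufficient for all nondegenerate $C^\gamma$ equations to be well posed.

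Both results come from studying the rate at which neighbouring solutions separate. If $f\in C^{\gamma_H}$ and $Df$ is split into dyadic frequency bands, each band contributes to $\int Df(y)dB$ a process resembling a Brownian motion of bounded variance. The main point is that different bands are almost orthogonal, so that $L$ bands give an exponential rate of order $L$ and not $L^2$. This is just enough for uniqueness, because $\sum1/L$ diverges. We prove the orthogonality by conditioning on the driving path on {\em both} sides of a time interval. In the example the rate is of order $L^{1+2\nu}$, and solutions separate in a time which does not depend on how close they were at the start.

Section \ref{s2} states the two theorems and proves the estimates common to both. The proofs are completed in sections \ref{s3} and \ref{s4}. In section \ref{s5} a different construction shows that uniqueness and strong existence can fail for every $\gamma<\gamma_H$ when $\frac14<H<\frac12$. In that range we prove only this negative statement.

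Several ingredients come from earlier work. Reducing uniqueness to a linear equation driven by $\int Df\,dB$, and estimating this integral by freezing coefficients and using martingale inequalities, is the method of \cite{le,mp,mm}. Those papers need room in the exponents, whereas here not even a power of a logarithm can be lost. The comparison of an arbitrary solution with a flow, at the end of section \ref{s3}, follows \cite[Proposition 4.3]{d}. For It\^o equations, examples without strong solutions go back to Tsirelson \cite{ts} and Barlow \cite{ba}, and the instantaneous separation in section \ref{s4} is analogous to that found by Le Jan and Raimond \cite{lr} for rough isotropic Brownian flows. The closest negative result for fractional noise is that of Hess-Childs and Rowan \cite{hr}, who prove such separation for additive noise and a random time-dependent drift. In (\ref{eq1}) there is no drift and no dependence on time, so the separation has to be produced by the noise itself.
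\vspace{.2cm}\\
{\bf Notation.}

For non-integer $\gamma>0$, $C^\gamma$ is the usual space of bounded functions with a global H\"older condition. We work on the time interval $[0,1]$, which by scaling is no restriction. We take
\[B_t=c_H\int_\R\big((t-u)_+^{H-1/2}-(-u)_+^{H-1/2}\big)dW_u,\]
where $W$ is a two-sided $d$-dimensional Brownian motion for a filtration $(\F_t)$, possibly larger than its own, and each component of $B_t$ has variance $t^{2H}$. `Adapted' refers to $(\F_t)$. A solution is {\em strong} if it is adapted to the completed filtration of $(B_t)_{t\geq0}$.

For an interval $I=[s,t]$ we write $U_I=U_t-U_s$, and $I^-,I^+$ for the left and right halves of $I$. The {\em dyadic subintervals} of $I$ are $I$ and the intervals obtained from it by repeated bisection. Let $\F^I$ be generated by $\F_s$ and $(B_u)_{u\geq t}$, and put
\[\IE_I=\IE(\,\cdot\,|\F_s),\qquad\IE^I=\IE(\,\cdot\,|\F^I).\]
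For $a>0$ let $\br a=\max(a,1/a)$.

The letters $C,c$ denote positive constants, which may depend on $H$, the dimensions and $f$, but not on the intervals, scales or solutions considered. For a random variable $U$,
\[U=O(a)\quad\text{means}\quad\|U\|_{L^q}\leq Cq^Ca\ \text{ for all }q\geq2.\]
Such bounds can be added and multiplied, survive conditional expectation, and imply $\IP(|U|>\lambda a)\leq C\exp(-c\lambda^c)$. A bound holds on an event if it holds after multiplication by the indicator of that event. For martingale differences $D_i$ we have (see \cite{hi})
\begin{equation}\label{ros}
\Big\|\sum D_i\Big\|_{L^q}\leq Cq\Big\|\sum\IE(D_i^2|\text{past})\Big\|_{L^{q/2}}^{1/2}+Cq\Big(\sum\|D_i\|_{L^q}^q\Big)^{1/q}.
\end{equation}
In particular a sum of $m$ martingale differences, each $O(a)$, is $O(m^{1/2}a)$.

We need two standard facts about Cameron--Martin shifts. Let $\beta$ be a real Lipschitz function which vanishes up to time $r\geq0$ and is eventually constant, and suppose that
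\[\|\beta\|_H^2=c\int|\omega|^{2H-1}|\widehat{\beta'}(\omega)|^2d\omega\]
is finite. Fractional differentiation gives $\beta(t)=c_H\int_r^t(t-u)^{H-1/2}\psi(u)du$, where $\|\psi\|_{L^2(r,\infty)}=\|\beta\|_H$ for the right choice of $c$. First, taking $\zeta=\int\psi\,dW/\|\beta\|_H$, we can write
\begin{equation}\label{cm1}
B=\tilde B+\zeta\beta/\|\beta\|_H,
\end{equation}
where $\zeta$ is standard normal in $\R^d$ and independent of $(\F_r,\tilde B)$. Secondly, for a unit vector $e$, the law of $B+\beta e$ is equivalent to that of $B$, and the density has second moment at most $\exp\|\beta\|_H^2$. Approximating by continuous maps, we see that for any Borel map $F$ from paths to paths
\begin{equation}\label{cm2}
F(B+\beta e)\to F(B)\ \text{ in probability as }\|\beta\|_H\to0.
\end{equation}

\section{The case $H>\frac12$.}\label{s2}

In this section and the next two, $\frac12<H<1$. We put $\delta=(2H-1)/4$, so that $H=\frac12+2\delta$ and $0<\delta<\frac14$. Let $f\in C^\gamma$ with $\frac1H-1<\gamma<1$, a range which contains $\gamma_H$.

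\begin{defn}\label{def1}
A {\em solution} of $dy=f(y)dB$ on an interval is a path $y$, H\"older continuous of every order less than $H$, such that $y_I=\int_If(y)dB$ in Young's sense for every subinterval $I$.
\end{defn}

By \cite[Remark 1]{d} this agrees with the definition used there, and by \cite[Theorem 2.2]{d} solutions exist from every starting point. If $\alpha<H$ and $\alpha(1+\gamma)>1$, Young's inequality bounds the H\"older seminorm of any solution by $\|y\|_\alpha\leq C\|B\|_\alpha(1+\|y\|_\alpha^\gamma)$. Since $\gamma<1$ it follows that
\begin{equation}\label{apr}
\|y\|_\alpha\leq K,\qquad|y_t-y_s-f(y_s)(B_t-B_s)|\leq K(t-s)^{\alpha(1+\gamma)},
\end{equation}
where $K=C(1+\|B\|_\alpha)^C$. In particular every adapted solution satisfies $y_I=O(|I|^H)$.

\begin{thm}\label{tha}
Let $f\in C^{\gamma_H}$ have rank $n$ at every point. Then, with probability 1, any two solutions on any interval which agree at one time agree throughout. The solution of (\ref{eq1}) is strong, and the maps $y_s\mapsto y_t$ form a flow of homeomorphisms of $\R^n$.
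\end{thm}

The rank condition is needed, as $f(y)=\min(|y|^{\gamma_H},1)$ shows when $n=d=1$. The next theorem shows that the exponent cannot be lowered.

\begin{thm}\label{thb}
Let $n=d\geq2$ and $\nu>0$. There is a symmetric matrix function $f$ with $|f-\Id|\leq\frac12$ and
\[|f(y)-f(y')|\leq C|y-y'|^{\gamma_H}\Big(\log\frac1{|y-y'|}\Big)^\nu\qquad\text{for }0<|y-y'|\leq\tfrac12,\]
such that for every $y_0\in\R^n$ and $0<T\leq1$:

(a) equation (\ref{eq1}) has no strong solution on $[0,T]$;

(b) on a suitable probability space it has two adapted solutions which, with probability 1, are not identical on $[0,T]$.
\end{thm}

The proofs rest on the following estimates.\vspace{.3cm}\\
{\bf Analysis of oscillatory integrals.}

For $I=[s,t]$ let $A_I(U,V)=\int_I(U_u-U_s)dV_u$, a Young integral. If $h=2^{-m}|I|$ then, summing over dyadic subintervals $J$ of $I$,
\begin{equation}\label{chen}
A_I(U,V)=\sum_{|J|>h}U_{J^-}V_{J^+}+\sum_{|J|=h}A_J(U,V)=\sum_JU_{J^-}V_{J^+}.
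\end{equation}
For adapted $U$ we also have, by induction on $m$,
\begin{equation}\label{mart}
U_I=\IE_IU_I+\sum_{|J|>h}(\IE_{J^+}-\IE_J)U_{J^+}+\sum_{|J|=h}(U_J-\IE_JU_J).
\end{equation}
In each sum in (\ref{mart}), the terms with a given value of $|J|$ are martingale differences.

Let $0<\tau,\kappa\leq1$. We call a real adapted process $G$, H\"older continuous of some order above $\frac12$, a {\em block of scale $\tau$ and bias $\kappa$} if for every interval $I$ on which it is defined, with $h=|I|$,
\begin{itemize}
\item[(B1)] $G_I=O(h^{1/2}\min(1,h/\tau)^{2\delta})$;
\item[(B2)] $\IE^IG_I=O(\tau^{1/2}+\kappa h)$;
\item[(B3)] there is an $\F^{I^-}$-measurable $\Gamma=O(h^{1/2})$ such that\\ $\IE_{I^+}(G_{I^+}-\Gamma)=O(h^{1/2+\delta/4})$.
\end{itemize}
The implied constants are to be uniform over the blocks under discussion. If the bias is not mentioned it is 1. Averages of blocks of a given scale and bias are again such blocks. Since $2\delta<\frac12$, (B1) and (B2) give
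\begin{equation}\label{mean}
\IE^IG_I=O(h^{1/2}\br{h/\tau}^{-2\delta}+\kappa h).
\end{equation}

\begin{lemma}\label{l1}
Let $X$ be an adapted process in $\R^m$ with $dX=\sigma dB$, where $\sigma$ is continuous and adapted, $|\sigma|\leq C$, $\sigma\sigma^T\geq c\,\Id$, and
\begin{equation}\label{hyp}
\sigma_I=O(\kappa|I|^{1/2}\br{|I|/\tau}^\delta)\quad\text{for all }I.
\end{equation}
Let $g$ be a real function with $|g|\leq C$ whose Fourier transform is supported in $\{\frac12\leq|\omega|\leq2\}$. Then $G=\tau^{1/2-H}\int g(\tau^{-H}X)dB^j$ is a block of scale $\tau$ and bias $\kappa$.
\end{lemma}

\begin{proof}
We start with an interval $J$ of length at most $\tau$, and put
\[Q_J(\phi,U)=\tau^{1/2-H}\int_J\phi(\tau^{-H}U)dB^j.\]
Suppose $U$ and $V$ have increments $O(|K|^H)$ on intervals $K\subseteq J$. We say that $U-V$ has {\em size} $a$ if its values on $J$ are $O(a\tau^H)$ and its increments are $O(a|K|^H)$. Let $\phi$ be a possibly random function such that the supremum of $|\phi|+|D\phi|+|D^2\phi|$ is $O(b)$. Then $\phi(\tau^{-H}U)-\phi(\tau^{-H}V)$ has values $O(ab)$ and increments $O(ab(|K|/\tau)^H)$, and the same holds for $\phi(\tau^{-H}U)$ with $a=1$. As $2H>1$, (\ref{chen}) gives
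\begin{equation}\label{young}
\begin{split}
Q_J(\phi,U)&=O(b\tau^{1/2-H}|J|^H),\\
Q_J(\phi,U)-Q_J(\phi,V)&=O(ab\tau^{1/2-H}|J|^H).
\end{split}
\end{equation}
In particular (B1) holds for $h\leq\tau$.

Let $X^r_u=X_r+\sigma_r(B_u-B_r)$ be the process frozen at time $r$, and let $G^r$ be defined like $G$ with $X^r$ in place of $X$. By (\ref{chen}) and (\ref{hyp}), and since $H+\frac12-\delta>1$, we have $A_K(\sigma,B)=O(\kappa|K|^{H+1/2}\br{|K|/\tau}^\delta)$. The increment of $X-X^r$ over $K=[u,v]$ is $A_K(\sigma,B)+(\sigma_u-\sigma_r)B_K$. So if $J\subseteq[r,r+\theta\tau]$ with $\theta\geq1$, then $X-X^r$ has size $\kappa\theta^2\tau^{1/2}$ on $J$, and
\begin{equation}\label{froz}
G_J-G^r_J=O(\kappa\theta^2\tau^{1-H}|J|^H).
\end{equation}
{\bf Claim.} If $J$ has left endpoint $u_0$, $|J|\leq\tau$, and $[u_0-2^N\tau,u_0+2^{N+1}\tau]\subseteq I$ for an integer $N\geq0$, then $\IE^IG_J=O(\kappa\tau+2^{-4N}\tau^{1/2})$.
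\vspace{.2cm}\\
{\bf Proof of claim.} Put $r_i=u_0-2^i\tau$ for $0\leq i\leq N$. Fix a smooth $\beta$ supported in $(-1,2)$ and equal to 1 on $[0,1]$, and apply (\ref{cm1}) to $\beta_i(u)=\beta((u-u_0)/(2^i\tau))$. By scaling we get
\[B=\tilde B+c(2^i\tau)^H\beta_i\zeta,\]
where $\zeta$ is independent of the $\sigma$-field $\mathcal G_i$ generated by $\F_{r_i}$ and $\tilde B$. This $\sigma$-field contains $\F^I$, and it determines the increments of $B$ on $J$. For $r\leq r_i$ the process $\tilde X^r=X^r-c(2^i\tau)^H\sigma_r\zeta$ is $\mathcal G_i$-measurable on $J$. Hence
\[\IE(G^r_J|\mathcal G_i)=Q_J(P_{\sigma_r}g,\tilde X^r),\qquad\text{where }P_\sigma g(y)=\IE g(y+c2^{iH}\sigma\zeta).\]
The operator $P_\sigma$ has Fourier multiplier $\exp(-\frac12c^24^{iH}\omega\cdot\sigma\sigma^T\omega)$. Near the support of $\hat g$ this function, and each of its derivatives in $\omega$ and $\sigma\sigma^T$, is bounded by a multiple of $2^{-4i}$. Cutting it off and inverting the Fourier transform, we find that $P_\sigma g$ and $P_\sigma g-P_{\sigma'}g$ are bounded, with their first two derivatives, by $C2^{-4i}$ and $C2^{-4i}|\sigma-\sigma'|$ respectively.

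Taking $i=N$, (\ref{young}) gives $\IE^IG^{r_N}_J=O(2^{-4N}\tau^{1/2})$. For $i<N$ we have $\sigma_{r_i}-\sigma_{r_{i+1}}=O(\kappa2^i\tau^{1/2})$, and so $\tilde X^{r_i}-\tilde X^{r_{i+1}}$ has size $\kappa4^i\tau^{1/2}$ on $J$. Conditioning first on $\mathcal G_i$ we obtain
\[\IE^I(G^{r_i}_J-G^{r_{i+1}}_J)=O(\kappa4^{-i}\tau).\]
Finally $G_J-G_J^{r_0}=O(\kappa\tau)$ by (\ref{froz}). Adding these bounds proves the claim.\vspace{.2cm}

For $h\leq\tau$, (B2) follows from (B1). For $h>\tau$, cut $I$ into consecutive intervals of length $\tau$, the last possibly shorter. All but at most three satisfy the hypothesis of the claim, and at most $C2^N$ of them have a given largest admissible $N$. Summing gives (B2).

To get (B1) for $h>\tau$, use (\ref{mart}) down to a length in $(\tau/2,\tau]$. The first term and the last sum are $O(h^{1/2})$. By (B2), the terms of the middle sum with $|J|=h'$ contribute $O((h/h')^{1/2}(\tau^{1/2}+h'))$, and these add up to $O(h^{1/2})$.

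For (B3) let $I=[s,t]$. If $\tau<h^{9/8}$ take $\Gamma=0$; by (B2) the error is $O(h^{9/16})$. Otherwise take $\Gamma=G^s_{I^+}$, which is $\F^{I^-}$-measurable. By (\ref{froz}), $G_{I^+}-\Gamma$ is $O(h^H)$ if $\tau\geq h$, and is $O((h/\tau)^3\tau)=O(h^{3/4})$ if $h^{9/8}\leq\tau<h$. All three exponents exceed $\frac12+\frac\delta4$.
\end{proof}

The next lemma expresses the orthogonality of different scales.

\begin{lemma}\label{l2}
If $G,G'$ are blocks of scales $\tau,\tau'$ then, summing over the dyadic subintervals of $I$,
\[\sum_J\IE_J(G_{J^-}G'_{J^+})=O\big(|I|\br{\tau/\tau'}^{-\delta/2}+|I|^{1+\delta/4}\big).\]
The same bound holds for $\IE_IA_I(G,G')$.
\end{lemma}

\begin{proof}
Let $h=|J|$, and let $\Gamma$ be given by (B3) for $G'$ and $J$. We can write $\IE_J(G_{J^-}G'_{J^+})$ either as $\IE_J(G_{J^-}\IE_{J^+}G'_{J^+})$ or as
\[\IE_J\big(\Gamma\,\IE^{J^-}G_{J^-}\big)+\IE_J\big(G_{J^-}\IE_{J^+}(G'_{J^+}-\Gamma)\big).\]
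By (\ref{mean}) the first form is $O(h\br{h/\tau'}^{-2\delta}+h^{3/2})$ and the second is $O(h\br{h/\tau}^{-2\delta}+h^{1+\delta/4})$. Using the better of the two,
\[\IE_J(G_{J^-}G'_{J^+})=O\big(h\br{h/\tau}^{-\delta}\br{h/\tau'}^{-\delta}+h^{1+\delta/4}\big).\]
There are $|I|/h$ intervals of length $h$, and
\[\br{h/\tau}^{-\delta}\br{h/\tau'}^{-\delta}\leq\br{\tau/\tau'}^{-\delta/2}\br{h/\tau}^{-\delta/2}.\]
Summing over $h$ gives the first assertion. The second follows from (\ref{chen}), where the series converges in $L^q$ by (B1).
\end{proof}

Now fix $L\geq2$ and scales $\tau_1,\cdots,\tau_L$ with $\tau_{k+1}\leq\tau_k/2$. By a {\em sum of $L$ blocks} we mean a sum with one block of each of these scales.

\begin{lemma}\label{l3}
Let $I=[s,t]$ with $|I|\leq1/L$.

(a) If $G,G'$ are sums of $L$ blocks then $G_I=O((L|I|)^{1/2})$ and $A_I(G,G')=O(L|I|)$.

(b) Let $G$ be a square matrix, each entry of which is $\ell$ times a sum of $L$ blocks. Let $\GG=\int_IdG_u(G_u-G_s)$, and let $\Phi$ solve $d\Phi=dG\,\Phi$ with $\Phi_s=\Id$. Then there is an $\F_t$-measurable $N=O(\ell(L|I|)^{1/2})$ such that $|G_I|\leq N$, $|\GG|\leq CN^2$ and, if $N$ is at most a small constant $c_0$,
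\[\sup_{u\in I}|\Phi_u-\Id|\leq CN,\qquad|\Phi_t-\Id-G_I-\GG|\leq CN^3.\]
\end{lemma}

\begin{proof}
Let $m$ be the least integer with $2^m\geq L^{8/\delta}$, so that $m\leq C\log L$, and let $h=2^{-m}|I|$. Summing (\ref{mean}) over the blocks gives
\begin{equation}\label{means}
\IE_JG_J=O(|J|^{1/2}+L|J|).
\end{equation}
So the first term and the middle sum of (\ref{mart}) are together $O(m|I|^{1/2}+L|I|)$, which is $O((L|I|)^{1/2})$. For $|J|=h$, Lemma \ref{l2} gives
\[\IE_JG_J^2=2\IE_JA_J(G,G)=O(Lh+L^2h^{1+\delta/4})=O(Lh),\]
and (B1) gives $G_J=O(Lh^{1/2})$. By (\ref{ros}), for $q\geq4$ the last sum in (\ref{mart}) has $L^q$ norm at most $Cq^C((L|I|)^{1/2}+2^{m/4}Lh^{1/2})$. Since $2^{m/4}Lh^{1/2}\leq|I|^{1/2}$, this proves the bound for $G_I$.

Next use $A_I(G,G')=\sum_JG_{J^-}G'_{J^+}$. By the bound just proved each term is $O(L|J|)$. If we subtract from each term its conditional mean under $\IE_J$, the terms of length $h'$ add up to $O((|I|/h')^{1/2}Lh')$, and the total is $O(L|I|)$. The conditional means with $|J|\leq h$ add up to $O(L|I|)$ by Lemma \ref{l2}. By (\ref{means}) each of the others is $O((L|J|)^{1/2}(|J|^{1/2}+L|J|))$, so they add up to $O(mL^{1/2}|I|+(L|I|)^{3/2})=O(L|I|)$. This proves (a).

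By (a) and Kolmogorov's criterion for rough paths \cite[Theorem 3.1]{fh}, whose constant stays bounded as $q\to\infty$, there is $N=O(\ell(L|I|)^{1/2})$ with
\[|G_J|\leq N(|J|/|I|)^{2/5},\qquad|A_J(G^{ab},G^{a'b'})|\leq N^2(|J|/|I|)^{4/5}\]
for all intervals $J\subseteq I$ and all pairs of entries. By Lyons' extension theorem \cite[Theorem 2.2.1]{l98}, these bounds imply that the $k$-fold iterated integral of $G$ over any $J\subseteq I$ is at most $(CN)^k$. Part (b) follows on summing the Picard series for $\Phi$.
\end{proof}

\section{Uniqueness when $\gamma=1/(2H)$.}\label{s3}

Here we prove Theorem \ref{tha}. Suppose to begin with that $f$ is also $2\pi$-periodic in each variable, so that $ff^T\geq c\,\Id$. Let $\chi$ be smooth and even, equal to 1 for $|\omega|\leq1$ and to 0 for $|\omega|\geq2$. Let $f^{(L)}$ be obtained from $f$ by the Fourier multiplier $\chi(2^{-L}\omega)$. The $f^{(L)}$ are bounded in $C^{\gamma_H}$ and $|f-f^{(L)}|\leq C2^{-\gamma_HL}$, so they are uniformly nondegenerate for large $L$.

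We let $L$ run through large powers of 2, and write $\phi_{s,t}$ or $\phi_I$ for the smooth flow of $dy=f^{(L)}(y)dB$. Multiples of $2^{-8L}$ will be called {\em grid times}.

\begin{lemma}\label{l4}
With probability 1 there is $T>0$ such that, for infinitely many $L$, we have $\sup_y|D\phi_{s,t}(y)|\leq2^{\delta L/2}$ for all grid times $s,t$ with $0\leq t-s\leq T$.
\end{lemma}

\begin{proof}
Let $\tau_k=2^{-k/H}$. Since $f^{(-1)}$ is constant and $2^{k(1-\gamma_H)}=\tau_k^{1/2-H}$, we have
\[Df^{(L)}(y)=\sum_{k=0}^LD(f^{(k)}-f^{(k-1)})(y)=\sum_{k=0}^L\tau_k^{1/2-H}g_k(\tau_k^{-H}y),\]
where the components of $g_k$ are as in Lemma \ref{l1}. For any adapted solution $X$ of the smoothed equation, $\sigma=f^{(L)}(X)$ satisfies $\sigma_I=O(|I|^{1/2})$. So the entries of $G=\sum_j\int Df_j^{(L)}(X)dB^j$ are sums of $L+1$ blocks. The derivative of the flow along $X$ solves $d\Phi=dG\,\Phi$.

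Say that a dyadic subinterval $I=[u,v]$ of $[0,1]$ has {\em level} $i\geq0$ if $|I|=2^{-i}/(2L)$. Call it {\em bad at $y$} if $|D\phi_I(y)|>1+2^{-i/4}$, in the operator norm. If $y$ is $\F_u$-measurable then Lemma \ref{l3}(b) applies with $N=O(2^{-i/2})$, and badness requires $N>c2^{-i/4}$. Its probability is therefore at most $C\exp(-c2^{ci})\leq Ce^{-4i^3}$.

Let $p_I$ be the essential supremum of $\IP(I\text{ is bad at }y\,|\F_u)$ over all $\F_u$-measurable $y$. This family of random variables is closed under maxima, so $p_I$ is the limit of an increasing sequence from it, and $\IE p_I\leq Ce^{-4i^3}$. Hence
\[R_L=\sum_{i\geq0}e^{3i^3}\sum_{I\text{ of level }i}|I|p_I\]
has bounded expectation, and $\liminf R_L<\infty$ with probability 1. It is enough to show that for each integer $R$ there is $T>0$ such that, with probability 1, the required bound holds for all large $L$ with $R_L\leq R$.

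Fix a grid time $s$ and a point $y$. Call $I=[u,v]\subseteq[s,s+T]\cap[0,1]$ bad if it is bad at $\phi_{s,u}(y)$, and let $Z_i$ be the number of bad intervals of level $i$. If $R_L\leq R$, the sum of $p_I$ over the intervals of level $i$ in $[s,s+T]$ is at most
\[2^{i+1}L\min(T,Re^{-3i^3})\leq\mu_i,\qquad\text{where }\mu_i=4L(TR)^{1/2}e^{-i^3}.\]
For $\lambda>0$ the products of the factors $\exp(\lambda1_{\{I\text{ bad}\}}-(e^\lambda-1)p_I)$, taken in order of time over one level, form a supermartingale. Optimising in $\lambda$ gives
\[\IP(Z_i\geq z,\ R_L\leq R)\leq(e\mu_i/z)^z\qquad\text{for }z>\mu_i.\]
Take $z=z_i=\delta L/(20(i+1)^2)$. Then
\[\log(z_i/e\mu_i)\geq i^3-2\log(i+1)+\tfrac12\log(1/TR)-C.\]
So we can choose $T\leq\delta/12$, independent of $L$, such that the last probability is at most $2^{-(12n+10)L}$ for every $i$. By periodicity and the Borel--Cantelli lemma, the following holds with probability 1 for all large $L$ with $R_L\leq R$. We have $Z_i<z_i$ for all grid times $s$, all $y$ in the lattice $2\pi2^{-12L}\mathbb Z^n$, and all $i\leq8L$.

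Call an interval between consecutive grid times {\em elementary}. The first four derivatives of $f^{(L)}$ are bounded by $C2^{4L}$, and $2^{4L}\|B\|_\alpha2^{-8\alpha L}\to0$ if $\frac12<\alpha<H$. So for large $L$ the standard estimates for smooth Young equations give
\begin{equation}\label{elem}
|D\phi_I|\leq2,\quad|D^2\phi_I|\leq1\quad\text{everywhere, for all elementary }I.
\end{equation}

Let $s<t\leq s+T$ be grid times and let $y$ be a lattice point. Write $[s,t]$ as a union of at most $2LT$ intervals of level 0 and at most two of each higher level. Then bisect bad intervals until every interval is elementary or not bad. We estimate $D\phi_{s,t}(y)$ by the chain rule. The original intervals which remain contribute a factor at most $C2^{2LT}$. There are at most $2\sum Z_i\leq\delta L/6$ others, and each contributes at most 2. Thus
\[|D\phi_{s,t}(y)|\leq\Lambda,\qquad\text{where }\Lambda=C2^{\delta L/3}.\]

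Finally we show by induction on $t-s$ that $|D\phi_{s,t}|\leq2\Lambda$ everywhere. Write $\phi_{s,t}$ as a composition of elementary steps. The chain rule, (\ref{elem}) and the bound for shorter intervals give $|D^2\phi_{s,t}|\leq2^{8L}(2\Lambda)^3$. Comparing with the nearest lattice point, we get $|D\phi_{s,t}|\leq\Lambda+C2^{-4L}\Lambda^3$. For large $L$ this is at most $2\Lambda$, and $2\Lambda\leq2^{\delta L/2}$.
\end{proof}

\noindent{\em Proof of Theorem \ref{tha}.} Suppose first that $f$ is periodic, and fix a path for which Lemma \ref{l4} holds. Constants may now depend on this path. Choose $\alpha<H$ with $\alpha(1+\gamma_H)=1+\delta$, which is possible as $H(1+\gamma_H)=1+2\delta$. Let $y$ be any solution, and let $u<v$ be consecutive multiples of $2^{-L}$. Applying (\ref{apr}) to both $f$ and $f^{(L)}$ gives
\[|y_v-\phi_{u,v}(y_u)|\leq C2^{-(1+\delta)L}+C2^{-(\gamma_H+\alpha)L}\leq C2^{-(1+\delta)L}.\]
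If $L$ is as in the lemma and $s<t\leq s+T$ are multiples of $2^{-L}$, it follows that
\[|y_t-\phi_{s,t}(y_s)|\leq\sum_{[u,v]\subseteq[s,t]}|\phi_{v,t}(y_v)-\phi_{v,t}(\phi_{u,v}(y_u))|\leq C2^{-\delta L/2}.\]
Suppose another solution $\tilde y$ agrees with $y$ at time $s_0$, and let $s$ be the next multiple of $2^{-L}$. Then $|y_s-\tilde y_s|\leq C2^{-L}$ by (\ref{apr}), so $|y_t-\tilde y_t|\leq C2^{-\delta L/2}$. Letting $L\to\infty$ shows that $y=\tilde y$ from time $s_0$ to time $s_0+T$, and by repetition at all later times.

For general $f$, we cover $\R^n$ by countably many open balls, on each of which $f$ agrees with a periodic nondegenerate $C^{\gamma_H}$ function. Such a function is obtained by adding to $f(y_1)$ a periodised cut-off of $f-f(y_1)$, supported close to $y_1$. By the periodic case, with probability 1 no two solutions can branch inside any of these balls, and this gives uniqueness forwards in time. Since $B_{1-t}-B_1$ is again a fractional Brownian motion, we also have uniqueness backwards in time.

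By (\ref{apr}), compactness and uniqueness, solutions depend continuously on their value at any given time, so they form a flow of homeomorphisms. For the same reason the solution of (\ref{eq1}) is the limit of the solutions with mollified coefficients, and so it is strong.\qed

\section{An example in the plane}\label{s4}

We now prove Theorem \ref{thb}. We take $n=d=2$. In higher dimensions we add the equations $dy^i=dB^i$ for $i>2$ and apply the argument to the first two coordinates. We may suppose $\nu\leq\frac1{100}$.

Let $\xi_k$ be the unit vector at angle $k\pi/3$, and let $v_k$ be a unit vector perpendicular to it. Put $\tau_k=(k!)^{-10/\delta}$ and $r_k=\tau_k^H$, so that
\begin{equation}\label{gaps}
r_k/r_{k-1}\leq k^{-20},\qquad\br{\tau_k/\tau_l}^{-\delta}\leq\max(k,l)^{-10}\quad(k\neq l).
\end{equation}
For a small $\eta>0$, fixed in Lemma \ref{l5}, define
\begin{equation}\label{ex}
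f(y)=\Id+\eta\sum_{k=1}^\infty k^\nu\tau_k^{1/2}\sin(\xi_k\cdot y/r_k)\,v_kv_k^T.
\end{equation}
Then $|f-\Id|\leq C\eta\leq\frac12$. We have $\tau_l^{1/2}=r_l^{\gamma_H}$, and for $r_{k+1}\leq r<r_k$
\[\sum_ll^\nu r_l^{\gamma_H}\min(2,r/r_l)\leq Ck^\nu r^{\gamma_H}.\]
So $f$ has the required modulus of continuity.

We first compute the variance produced by one term of (\ref{ex}).

\begin{lemma}\label{l5}
There is $w>0$ such that the following holds if $\eta$ is small enough. Let $J=[r,r+\theta\tau_l]$ with $\theta\geq1$, let $y$ be $\F_r$-measurable, and let
\[\Gamma=\tau_l^{1/2-H}\int_J\cos\big(\xi_l\cdot\{y+f(y)(B_u-B_r)\}/r_l\big)\,d(v_l\cdot B_u).\]
Then $\IE_J\Gamma^2=|J|(w'+O(\theta^{H-1}))$, where $w'$ is a random variable with values in $[0.99w,1.01w]$.
\end{lemma}

\begin{proof}
After a translation and scaling of time we may take $r=0$ and $\tau_l=r_l=1$. Write $B=\mu+\hat B$, where $\mu_u=\IE(B_u|\F_0)$. Then $\mu'_u=O(u^{H-1})$, and $\hat B$ is independent of $\F_0$ with a rotation-invariant law. So after an $\F_0$-measurable rotation
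\[\Gamma=\int_0^\theta\cos(\vartheta+aB^1)(b_1dB^1+b_2dB^2),\]
where $\vartheta,a,b_1,b_2$ are $\F_0$-measurable, $b_1^2+b_2^2=1$, and $a$ and $b_2^2$ are within $C\eta$ of 1. The $dB^1$ term is an exact differential, so its integral is bounded.

Let $\Gamma'=\int_0^\theta\cos(\vartheta+aB^1)dB^2$. The two components are conditionally independent, so
\[\IE_J\Gamma'^2=2\iint_{0<s<t<\theta}p(s,t)q(s,t)\,ds\,dt,\]
where $p(s,t)=\IE_J\{\cos(\vartheta+aB^1_s)\cos(\vartheta+aB^1_t)\}$ and $q=\partial_s\partial_t\IE_J(B^2_sB^2_t)$. The covariance of $\hat B$ is that of fractional Brownian motion less that of the original $\mu$, so
\[q(s,t)=H(2H-1)(t-s)^{2H-2}+O((st)^{H-1}).\]
If $V_\pm$ is the variance of $\hat B^1_t\pm\hat B^1_s$, then
\[2p(s,t)=\cos(a\mu^1_t-a\mu^1_s)e^{-a^2V_-/2}+\cos(2\vartheta+a\mu^1_t+a\mu^1_s)e^{-a^2V_+/2}.\]
Here $V_+\geq ct^{2H}$ and $V_-\geq c(t-s)^{2H}$. Also $\mu_t-\mu_s=O((t-s)s^{H-1})$, and hence $0\leq(t-s)^{2H}-V_-\leq C(t-s)^2s^{2H-2}$. As $2H>1$, it follows that $|p|\leq Ce^{-(t-s)}$ and
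\[2p(s,t)=e^{-a^2(t-s)^{2H}/2}+O(s^{H-1}e^{-(t-s)}).\]
Integrating, we get $\IE_J\Gamma'^2=\theta w(a)+O(\theta^H)$, where
\[w(a)=H(2H-1)\int_0^\infty x^{2H-2}e^{-a^2x^{2H}/2}dx.\]
Since $\Gamma-b_2\Gamma'$ is bounded, $\IE_J\Gamma^2=\theta b_2^2w(a)+O(\theta^H)$. We take $w=w(1)$ and $w'=b_2^2w(a)$.
\end{proof}

In the next two lemmas $X$ and $Y$ are any two adapted solutions on the interval concerned, and $Z=Y-X$.

\begin{lemma}\label{l6}
Let $k$ be large and let $I=[s,t]$ with $\frac12k^{-3/2}\leq|I|\leq k^{-3/2}$. There is an event $\Omega_I\in\F_t$, of probability at least $1-Ck^{-10}$, such that on $\{|Z_s|\geq r_{k+1}\}$
\[\IE_I(1_{\Omega_I}|Z_t|^{-1})\leq(1-ck^{1+2\nu}|I|)|Z_s|^{-1}+2/r_{k-2}.\]
\end{lemma}

\begin{proof}
{\em The linear equation.} For $0\leq\vartheta\leq1$ the scalar process $\xi_l\cdot(X+\vartheta Z)$ has coefficient $\sigma=\xi_l^T\{(1-\vartheta)f(X)+\vartheta f(Y)\}$, and $|\sigma|\geq\frac12$. The $l$th term of (\ref{ex}) does not appear in $\sigma$, since $\xi_l\cdot v_l=0$. So the increment of $\sigma$ over an interval of length $h$ is $O(a)$, where by (\ref{gaps})
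\[\begin{split}a=\sum_{m\neq l}m^\nu\tau_m^{1/2}\min(1,h/\tau_m)^H&\leq h^{1/2}\sum_{m\neq l}m^\nu\br{h/\tau_m}^{-\delta}\\&\leq Cl^{-8}h^{1/2}\br{h/\tau_l}^\delta.\end{split}\]
By Lemma \ref{l1}, the processes
\[\begin{split}
U^l&=\tau_l^{1/2-H}\int_0^1d\vartheta\int\cos(\xi_l\cdot(X+\vartheta Z)/r_l)\,d(v_l\cdot B),\\
S^l&=\tau_l^{1/2-H}\int\{\sin(\xi_l\cdot Y/r_l)-\sin(\xi_l\cdot X/r_l)\}\,d(v_l\cdot B)
\end{split}\]
are blocks of scale $\tau_l$ and bias $l^{-8}$. With $M_l=v_l\xi_l^T$ we have
\[dZ=dG\,Z+r_{k+2}dF,\qquad G=\eta\sum_{l\leq k+1}l^\nu M_lU^l,\quad F=\eta\sum_{l\geq k+2}l^\nu\frac{r_l}{r_{k+2}}v_lS^l.\]
For $l\geq k+2$, a block of scale $\tau_l$ multiplied by $(\tau_l/\tau_{k+2})^{2\delta}$ is a block of scale $\tau_{k+2}$. Since $\sum_{l\geq k+2}(l/k)^\nu(\tau_l/\tau_{k+2})^{1/2}\leq C$, the components of $k^{-\nu}F$ are blocks of scale $\tau_{k+2}$. So Lemma \ref{l3}(b) applies, with $L=k+2$ and $\ell=k^\nu$, to the linear equation in $\R^3$ satisfied by $(Z,r_{k+2})$. It gives $N=O(k^{\nu-1/4})$. Decreasing $c_0$ if necessary, we have
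\begin{equation}\label{stay}
\sup_{u\in I}|Z_u-Z_s|\leq\tfrac14(|Z_s|+r_{k+2})\qquad\text{if }N\leq c_0.
\end{equation}
The indicator of $\{N>c_0\}$ is $O(k^{-10})$, since it is at most $(N/c_0)^{50}$. We shall take $\Omega_I\subseteq\{N\leq c_0\}$, so (\ref{stay}) gives the result on $\{|Z_s|>r_{k-2}\}$. For the rest of the proof we work on the event $\{r_{k+1}\leq|Z_s|\leq r_{k-2}\}$.

Let $e=Z_s/|Z_s|$ and $\GG=\int_IdG_u(G_u-G_s)$. When $N\leq c_0$, the vector $Z_t/|Z_s|$ differs from $e+G_Ie+\GG e$ by at most $C(N^3+k^{-20})$. By Taylor's formula, $|Z_s|/|Z_t|$ then differs by at most $C(N^3+k^{-20})$ from
\[\Pi=1-e\cdot G_Ie-e\cdot\GG e+\tfrac32(e\cdot G_Ie)^2-\tfrac12|G_Ie|^2.\]
When $N>c_0$ we have $|\Pi|\leq CN^3$. Hence
\begin{equation}\label{tay}
1_{\{N\leq c_0\}}|Z_s|/|Z_t|=\Pi+O(k^{4/5}|I|).
\end{equation}

{\em The mean of $\Pi$.} The biases are summable, so (\ref{mean}) gives $\IE_JG_J=O(k^\nu|J|^{1/2})$ for every $J\subseteq I$. In particular $\IE_IG_I=O(k^{4/5}|I|)$. Let $m$ be least with $2^m\geq k^{8/\delta}$, let $h=2^{-m}|I|$, and apply the first identity in (\ref{chen}) to two entries of $G$. By Lemma \ref{l3}(a), each term with $|J|>h$ has conditional mean $O(k^{1/2+2\nu}|J|)$, and there are $m\leq C\log k$ such lengths. In the terms with $|J|=h$, the pairs $U^l,U^{l'}$ with $l\neq l'$ contribute $O(k^{2\nu}|I|)$ in all, by Lemma \ref{l2} and (\ref{gaps}). Therefore
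\[\IE_IA_I(G^{ab},G^{a'b'})=\tfrac12\eta^2\sum_{l\leq k+1}l^{2\nu}M_l^{ab}M_l^{a'b'}V_l+O(k^{4/5}|I|),\]
where $V_l=\sum_{|J|=h}\IE_I(U^l_J)^2$. Since $M_l^2=0$, this gives $\IE_I\GG=O(k^{4/5}|I|)$. A product of two increments over $I$ is the sum of the two corresponding iterated integrals, so we obtain
\begin{equation}\label{pi}
\IE_I\Pi=1+\tfrac12\eta^2\sum_{l\leq k+1}l^{2\nu}V_l\psi_l+O(k^{4/5}|I|).
\end{equation}
Here, if $\varphi_l$ is the angle from $e$ to $\xi_l$,
\[\psi_l=\cos^2\varphi_l\,(3\sin^2\varphi_l-1)=-\tfrac18-\tfrac12\cos2\varphi_l-\tfrac38\cos4\varphi_l.\]
Thus $|\psi_l|\leq1$ and $\psi_l+\psi_{l+1}+\psi_{l+2}=-\frac38$.

{\em The variances.} By (B1), $V_l=O(|I|)$. So the terms of (\ref{pi}) with $l<\sqrt k$ or $l>k-3$ can be absorbed in the error. Suppose $\sqrt k\leq l\leq k-3$, so that $\tau_l$ is smaller than any fixed power of $1/k$ when $k$ is large. Choose a length $h_l\in[k\tau_l,2k\tau_l)$ of dyadic subintervals of $I$. By (B1) and (B2), $\IE_J(U^l_{J^-}U^l_{J^+})=O(|J|^{1/2}(\tau_l^{1/2}+|J|))$. Summing over $h_l<|J|\leq h$ gives
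\[V_l=\sum_{|J|=h_l}\IE_I(U^l_J)^2+O(k^{-1/2}|I|).\]
Let $J=[r,r+h_l]$, and let $\Gamma$ be as in Lemma \ref{l5} with $y=X_r$. By (\ref{froz}), freezing $\xi_l\cdot(X+\vartheta Z)$ at time $r$ changes the inner integral in $U^l_J$, with its factor $\tau_l^{1/2-H}$, by $O(k^3\tau_l)$. For $\vartheta=0$ the frozen integral is $\Gamma$, so $\Gamma=O(|J|^{1/2})$. On the event $\{|Z_r|\leq2r_{k-2}\}$ the frozen processes for $\vartheta$ and for 0 differ by a process of size at most $C(r_{k-2}/r_l+kr_{k-2}^{1/2})\leq Ck^{-20}$, because $f\in C^{1/2}$. So on this event (\ref{young}) gives
\[U^l_J-\Gamma=O(k^3\tau_l+k^{-19}\tau_l^{1/2})=O(k^{-1}|J|^{1/2}).\]
By (\ref{stay}) this event can fail only when $N>c_0$, so the final bound holds without that restriction. Lemma \ref{l5} now gives
\[V_l=|I|(w_l+O(k^{H-1})),\qquad0.99w\leq w_l\leq1.01w.\]

Grouping consecutive values of $l$ in threes, we get $\sum l^{2\nu}w_l\psi_l\leq-ck^{1+2\nu}$ for large $k$. With (\ref{tay}) and (\ref{pi}) this shows that
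\[\IE_I\big(1_{\{N\leq c_0\}}|Z_s|/|Z_t|\big)\leq1-2ck^{1+2\nu}|I|+\mathcal E,\]
where $\mathcal E=O((k^{4/5}+k^{H+2\nu})|I|)$ is $\F_s$-measurable. We put $\mathcal E=0$ off the event on which we have been working, and take $\Omega_I=\{N\leq c_0,\ \mathcal E\leq ck^{1+2\nu}|I|\}$.
\end{proof}

\begin{lemma}\label{l7}
Let $T_k=\sum_{l>k}l^{-1-\nu}$. For all large $k$, if $X,Y$ are defined on $[s,s+T_k]$ then
\[\IP(Z_s\neq0,\ |Z_{s+T_k}|<r_k)\leq C/k.\]
\end{lemma}

\begin{proof}
Divide an interval of length $k^{-1-\nu}$ into $m=\lceil k^{1/2-\nu}\rceil$ equal parts by points $s_0<\cdots<s_m$. Lemma \ref{l6} applies to each part. Put
\[\Omega_0=\{|Z_{s_0}|\geq r_k\},\qquad\Omega_{i+1}=\Omega_i\cap\{|Z_{s_i}|\geq r_{k+1}\}\cap\Omega_{[s_i,s_{i+1}]}.\]
By induction, $e_i=\IE(1_{\Omega_i}|Z_{s_i}|^{-1})$ satisfies
\[e_i\leq\exp(-ck^{1+2\nu}(s_i-s_0))/r_k+2i/r_{k-2}.\]
By Markov's inequality and (\ref{gaps}),
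\[\IP(\Omega_0\setminus\Omega_m)\leq\sum_{i<m}(r_{k+1}e_i+Ck^{-10})\leq Ck^{-2}\]
and
\[\IP(\Omega_m,\ |Z_{s_m}|<r_{k-1})\leq r_{k-1}e_m\leq k^{10H/\delta}e^{-ck^\nu}+Ck^{-19}.\]
So $\IP(|Z_{s_0}|\geq r_k,\ |Z_{s_m}|<r_{k-1})\leq Ck^{-2}$. We apply this on consecutive intervals, with the indices $j,j-1,\cdots,k+1$, to get
\[\IP(|Z_s|\geq r_j,\ |Z_{s+T_k-T_j}|<r_k)\leq C/k.\]
Now let $j\to\infty$, using the continuity of $Z$ and Fatou's lemma.
\end{proof}

\noindent{\em Proof of Theorem \ref{thb}.} Suppose $X=F(B)$ is a strong solution on $[0,T]$, where $F$ is Borel. Let $e_1$ be the first coordinate vector and let $\beta_s(t)=\min(t_+,s)$, which has $\|\beta_s\|_H<\infty$. Put $Y^{m,s}=F(B+\beta_se_1/m)$. By equivalence of laws, $Y^{m,s}$ is adapted, it solves the equation driven by $B+\beta_se_1/m$, and $Y^{m,s}_s=Y^{m,T}_s$ almost surely. In particular $Y^{m,s}$ solves the original equation on $[s,T]$.

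If $Y^{m,T}_u=X_u$ for some $u<T$, then (\ref{apr}) gives
\[Y^{m,T}_v-X_v=f(X_u)e_1(v-u)/m+o(v-u)\qquad\text{as }v\downarrow u.\]
As $f(X_u)e_1\neq0$, each such $u$ is isolated from the right, so there are only countably many of them. By Fubini's theorem we can fix $s\in(0,T)$ such that $Y^{m,s}_s\neq X_s$ almost surely for every $m$. Choose $k$ with $s+T_k\leq T$, so large that the bound in Lemma \ref{l7} is less than $\frac12$. Then
\[\IP(|Y^{m,s}_{s+T_k}-X_{s+T_k}|\geq r_k)\geq\tfrac12\qquad\text{for all }m.\]
This contradicts (\ref{cm2}), and proves (a).

For (b), take $y_1\neq y_0$, and solve the equation from $y_0$ and from $y_1$ with the series (\ref{ex}) truncated. By (\ref{apr}) the joint laws of $W$, $B$ and these two solutions are tight. Let $(W,B,X,Y)$ be a weak limit as the truncation is removed. By continuity of the Young integral, $X$ and $Y$ are solutions for $f$. The increments of $W$ after time $t$ remain independent of all four processes up to time $t$. So $X,Y$ are adapted solutions for the filtration which these processes generate, and Lemma \ref{l7} gives $\IP(|Z_{T_k}|<r_k)\leq C/k$.

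Now take a second weak limit as $y_1\to y_0$. This gives two adapted solutions from $y_0$, and the same inequality holds for them because the event is open. By Fatou's lemma, with probability 1 we have $Z_{T_k}\neq0$ for infinitely many $k$. Since $T_k\to0$, this proves (b).\qed

\section{The case $\frac14<H<\frac12$.}\label{s5}

In this range $B$ has a canonical rough path lift, the limit of the lifts of its dyadic piecewise linear approximations \cite{cq}. The class $C^{\gamma_H}$ is now too large for the deterministic theory even to define solutions. As in \cite[Theorem 4.13]{d}, we avoid this difficulty by using a coefficient which is smooth except on a set that the solution leaves at once.

Take $n=d=6$ and write $y^*=(y^1,\cdots,y^4)$. Our first four equations will be $dy^*=dB^*$, and $f$ will be smooth where $y^*\neq0$. With probability 1, $B^*_t\neq0$ for all $t>0$, by (\ref{hit}) below. By a solution on $[0,T]$ we mean a continuous path with $y(0)=0$ and $y^*=B^*$ which satisfies (\ref{eq1}), in the rough path sense, on every compact subinterval of $(0,T]$.

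\begin{thm}\label{thc}
Let $\frac14<H<\frac12$ and $1<\gamma<\gamma_H$. There is a diagonal matrix function $f\in C^\gamma$ of the kind just described, with $|f-\Id|\leq\frac12$, such that for every $0<T\leq1$ the equation has, with probability 1, uncountably many solutions on $[0,T]$, but has no strong solution there.
\end{thm}

The idea is to use $|B^*|$ as a clock which switches on one shear at a time. This reduces the equation to a recurrence with no first step, as in Tsirelson's example \cite{ts}.\vspace{.3cm}\\
{\bf Construction of $f$.}

Fix $\frac14<\alpha<H$, and $A\geq2$ with $AH(\gamma_H-\gamma)\geq2$. Put
\[t_k=2^{-k^2},\quad I_k=[t_{k+1},t_k],\quad\rho_k=(t_kt_{k+1})^{H/2},\quad\tau_k=t_k^A,\quad\lambda_k=\tau_k^{-H}.\]
Let $(a,b)=(a(k),b(k))$ be $(5,6)$ for odd $k$ and $(6,5)$ for even $k$. Choose a smooth $\psi$ with $0\leq\psi\leq1$, supported in $(1,5)$ and equal to 1 on $[2,4]$. Let $\psi_k(y^*)=\psi(|y^*|/\rho_k)$. The last two equations of our system are
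\[dy^i=\Big(1+\sum_{k\geq5,\ a(k)=i}\lambda_k^{-\gamma}\psi_k(y^*)\sin(\lambda_ky^{b(k)})\Big)dB^i,\qquad i=5,6.\]
The $\psi_k$ have disjoint supports and $\rho_k^{-1}\leq\lambda_k$, so $f\in C^\gamma$ and $|f-\Id|\leq\frac12$.

For $0<\epsilon<1$ we have
\begin{equation}\label{hit}
\IP\Big(\inf_{u\geq t}|B^*_u|<\epsilon t^H\Big)\leq C\epsilon^{4-1/\alpha}.
\end{equation}
To see this, cover $[1,2]$ by intervals of length $\epsilon^{1/\alpha}$. For each of them, the probability that $B^*$ starts within $2\epsilon$ of the origin, or oscillates by more than $\epsilon$, is at most $C\epsilon^4$. Then use scaling and sum over the intervals $[2^jt,2^{j+1}t]$.

By (\ref{hit}) and the Gaussian tail of $\|B\|_\alpha$, for large $k$ there is an event $E_k$, determined by $B^*$ and of probability at least $1-C2^{-ck}$, on which the following hold:
\begin{itemize}
\item[(i)] for $j=k-1,k,k+1$ we have $|B^*|<\rho_j$ on $[0,t_{j+1}]$ and $|B^*|>5\rho_j$ on $[t_j/2,1]$;
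\item[(ii)] $\psi_k(B^*)=1$ on $[s_k,s_k+2t_k^2]\subseteq I_k$, where $s_k$ is the first time that $|B^*|=3\rho_k$.
\end{itemize}
On $E_k$ only the $k$th term of $f$ acts during $I_k$, and no term acts during $[t_k/2,t_k]$. So for any solution, $y^b-B^b$ has a constant value $u_k$ on $I_k$, while the increment of $y^a-B^a$ over $[t_{k+1},t]$ is $\mathrm{Im}(e^{i\lambda_ku_k}N_k(t))$, where
\[N_k(t)=\lambda_k^{-\gamma}\int_{t_{k+1}}^t\psi_k(B^*)e^{i\lambda_kB^b}dB^a,\qquad t\in I_k.\]
We write $N_k=N_k(t_k)$. We take $(\F_t)$ to be the filtration of $W$, and let $\mathcal H_k$ be generated by $\F_{t_{k+1}}$ and all the components $W^j$ with $j\neq a(k)$.

\begin{lemma}\label{l8}
(a) $\sup_{t\in I_k}|N_k(t)|=O(\lambda_k^{1-\gamma})$.

(b) If $\vartheta$ is $\F_{t_{k+1}}$-measurable, then $\mathrm{Im}(e^{i\vartheta}N_k)$ is Gaussian conditionally on $\mathcal H_k$. With probability at least $1-Ck^{-2}$ its conditional standard deviation is at least $k^2/\lambda_{k-1}$.
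\end{lemma}

\begin{proof}
The integrand in $N_k$ is independent of $B^a$ and has $C^\alpha$ norm $O(\lambda_k)$. The piecewise linear approximations to the integral are Wiener integrals of step functions against $B^a$. Since $\alpha>\frac12-H$, these step functions converge to the integrand in the Sobolev space of order $\frac12-H$, whose norm controls the Wiener integral. So $N_k(t)$ is a Wiener integral, conditionally on the other components of $B$. The same Sobolev bound shows that its increment over $J$ is $O(\lambda_k^{1-\gamma}|J|^H)$, and (a) follows from Kolmogorov's criterion.

For (b), we have $\mathrm{Im}(e^{i\vartheta}N_k)=\lambda_k^{-\gamma}\int_{I_k}\phi\,dB^a$, where $\phi=\psi_k(B^*)\sin(\vartheta+\lambda_kB^b)$ is $\mathcal H_k$-measurable. This is conditionally Gaussian. On $E_k$ let $K=[s_k,s_k+t_k^2]$, and define $w$ and $\beta$, with $\beta(0)=0$, by
\[w(t)=1_K(t)\{\phi(t+\tau_k)-\phi(t)\},\qquad\beta'(t)=w(t-\tau_k)-w(t).\]
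Then $\beta$ is supported in $I_k$ and $\int\phi\,d\beta=\|w\|_{L^2}^2$. Since $|e^{i\omega\tau}-1|^2\leq C|\omega\tau|^{1-2H}$, we also have $\|\beta\|_H\leq C\tau_k^{1/2-H}\|w\|_{L^2}$. By (\ref{cm1}), applied conditionally, the standard deviation is at least $c\lambda_k^{-\gamma}\tau_k^{H-1/2}\|w\|_{L^2}$.

For $t\in K$,
\[w(t)=2\sin\big(\tfrac12\lambda_k(B^b_{t+\tau_k}-B^b_t)\big)\cos\big(\vartheta+\tfrac12\lambda_k(B^b_{t+\tau_k}+B^b_t)\big).\]
Given $B^*$ and $\F_{t_{k+1}}$, both arguments are Gaussian with variance at least $c$. So $|w(t)|<k^{-4}$ with conditional probability at most $Ck^{-2}$. By Markov's inequality, $\|w\|^2_{L^2}\geq\frac12k^{-8}t_k^2$ except with probability $Ck^{-2}$. The standard deviation is then at least
\[ck^{-4}t_k\lambda_k^{\gamma_H-\gamma-1}\geq ck^{-4}2^{k^2}/\lambda_k.\]
This exceeds $k^2/\lambda_{k-1}$ for large $k$, because $\lambda_k/\lambda_{k-1}=2^{AH(2k-1)}$.
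\end{proof}

\noindent{\em Proof of Theorem \ref{thc}.} By Lemma \ref{l8} and the Borel--Cantelli lemma, with probability 1 we have $\sup_t|N_k(t)|\to0$, and there is $k_0$ such that $E_k$ occurs and $|N_k|\geq10\pi/\lambda_{k-1}$ for all $k\geq k_0$. We may suppose $t_{k_0}\leq T$. Since $a(k)=b(k\pm1)$, any sequence $(u_k)_{k\geq k_0}$ which tends to 0 and satisfies
\begin{equation}\label{rec}
u_{k-1}=u_{k+1}+\mathrm{Im}(e^{i\lambda_ku_k}N_k),\qquad k>k_0,
\end{equation}
defines a solution on $[0,t_{k_0+1}]$. This extends to $[0,1]$ by the theory for smooth coefficients.

We solve (\ref{rec}) by the `anti-integrable' method of Aubry and Abramovici \cite{aa}. Put $u_{k_0}=0$, choose any $m_k\in\{0,1\}$ for $k>k_0$, and consider the map which replaces each $u_k$, $k>k_0$, by
\[\lambda_k^{-1}\Big(2\pi m_k-\arg N_k+\arcsin\frac{u_{k-1}-u_{k+1}}{|N_k|}\Big).\]
It takes the compact convex set $\prod_k[-5\pi/\lambda_k,5\pi/\lambda_k]$ continuously into itself. By the Schauder--Tychonoff theorem it has a fixed point, and this satisfies (\ref{rec}). Different sequences $(m_k)$ give different fixed points, so there are uncountably many solutions.

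Now suppose $y=F(B)$ is a strong solution on $[0,T]$. Let $\beta_m$ rise linearly from 0 to $\pi/\lambda_{m-1}$ on $[t_m/2,t_m]$ and be constant before and after. Then $\|\beta_m\|_H=c\lambda_{m-1}^{-1}t_m^{-H}\to0$. Let $\tilde y=F(B+\beta_me_{a(m)})$, where $e_i$ is the $i$th coordinate vector. This process is adapted, agrees with $y$ up to time $t_m/2$, and solves the original equation after time $t_m$.

For $k<m$ let $z_k$ be component $b(k)$ of $\tilde y-y$ at time $t_{k+1}$, and put $d_k=|e^{i\lambda_kz_k}-1|$. On $E_m$ we have $z_{m-1}=\pi/\lambda_{m-1}$, so $d_{m-1}=2$. On $E_k$, for $k<m$,
\[z_{k-1}=z'+d_k\,\mathrm{Im}(e^{i\vartheta}N_k),\]
where $z'$, $d_k$ and $\vartheta$ are $\F_{t_{k+1}}$-measurable. A Gaussian variable with variance at least 1 lies within $\epsilon$ of $2\pi\mathbb Z$ with probability at most $C\epsilon$. So Lemma \ref{l8}(b) gives
\[\IP(d_k\geq k^{-2},\ d_{k-1}<(k-1)^{-2})\leq Ck^{-2}.\]
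Summing, we find that $|z_k|\geq k^{-2}/\lambda_k$ with probability at least $1-C/k$, for all $m>k$. If $k$ is fixed and large and $m\to\infty$, this contradicts (\ref{cm2}).\qed

\end{document}
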